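\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\TR}{\mathrm R}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\tO}{\widetilde O}

\title{Tensors of superlinear bounded-coefficient rank\\ from an NP oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
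\maketitle

\begin{abstract}
We construct, in deterministic polynomial time with an $\NP$ oracle, $n\times n\times n$ tensors with entries $\pm1$ that are not within entrywise distance $1/2$ of any sum of $n^{\rho}$ rank-one tensors with complex coefficients of modulus at most $2^{n^{\beta}}$. Here $\rho\ge1$ and $\beta>0$ are any constants with $\rho+\beta<2-\omega/3$, where $\omega$ is the exponent of matrix multiplication. In particular, one can take $\rho=1.2$. The result is unconditional and holds for all large $n$. Previous constructions in polynomial time, with or without an $\NP$ oracle, gave only linear bounds, even against exact decompositions with coefficients $0,\pm1$. The main step is a way to verify an entrywise product of low-rank tensors in less time than it takes to list their entries.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \emph{rank} of a tensor $T\in(\CC^n)^{\otimes3}$ is the least $r$ for which $T=\sum_{\ell=1}^r f_\ell\otimes g_\ell\otimes h_\ell$ with $f_\ell,g_\ell,h_\ell\in\CC^n$. Its \emph{border rank} is the least $r$ for which $T$ is a limit of such sums. We call the coordinates of $f_\ell,g_\ell,h_\ell$ the \emph{coefficients} of the sum. Up to a factor of two, rank is the number of multiplications needed to evaluate the bilinear map defined by $T$~\cite{Str73}.

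Almost all tensors have rank $\Theta(n^2)$, and it is a long-standing problem to construct one of superlinear rank. For tensors computable in polynomial time, Alexeev--Forbes--Tsimerman~\cite{AFT} obtained rank $3n-O(\log n)$. Landsberg--Micha{\l}ek~\cite{LM} obtained border rank $2.02n$, and Lovitz~\cite{Lov} recently raised this to $3n-o(n)$. The standard tools cannot give superlinear bounds. Substitution gains at most one unit for each dimension that it removes. Linear flattenings are subject to linear barriers~\cite{EGOW,Buc}, and in fact stop at $2n-1$~\cite{Lov}.

We obtain a polynomially superlinear bound under two relaxations of the problem. First, the construction may query an $\NP$ oracle, as in the work of Alman--Chen~\cite{AC} on rigid matrices. Second, we consider only sums whose coefficients have at most a stretched-exponential size. For $b\ge1$, let $\TR_b(T)$ be the least $r$ for which
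\[
 \Bigl\|T-\sum_{\ell=1}^r f_\ell\otimes g_\ell\otimes h_\ell\Bigr\|_\infty\le\frac12
\]
holds for some sum with complex coefficients of modulus at most $2^b$. Here $\|\cdot\|_\infty$ is the largest modulus of an entry. A \emph{sign tensor} is a tensor with entries $\pm1$, and $\omega$ is the exponent of matrix multiplication over $\CC$.

\begin{theorem}\label{thm:main}
Let $\rho\ge1$ and $\beta>0$ satisfy $\rho+\beta<2-\omega/3$. There is a deterministic polynomial-time algorithm with an $\NP$ oracle that, on input $1^n$, outputs a sign tensor $T_n\in(\CC^n)^{\otimes3}$ such that
\[
 \TR_{n^\beta}(T_n)>n^{\rho}
\]
for all sufficiently large $n$.
\end{theorem}

Since $\omega<2.372$~\cite{ADV}, one can take $(\rho,\beta)=(1.2,\,0.009)$ or $(1.1,\,0.1)$. The recently announced bound $\omega\le9/4$~\cite{OAI} extends the range to $\rho+\beta<5/4$.

The coefficient bound leaves a great deal of room. For comparison, Kronecker powers of a fixed decomposition have coefficients of size $n^{O(1)}$. The theorem also applies to degenerations and to circuits. A \emph{bilinear circuit} computes linear forms in each of its two input vectors, multiplies pairs of these forms, and outputs linear combinations of the products. Each of its linear gates forms a combination of two earlier values with complex scalars.

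\begin{corollary}\label{cor:main}
Let $\rho,\beta,T_n$ be as in Theorem~\ref{thm:main}, put $\kappa=n^{\beta/3}$, and let $n$ be large.
\begin{enumerate}
\item Suppose that $\sum_{\ell=1}^r f_\ell(t)\otimes g_\ell(t)\otimes h_\ell(t)\equiv t^dT_n \pmod{t^{d+1}}$, where $d\le\kappa$ and the polynomial vectors have coefficients of modulus at most $2^\kappa$. Then $r>n^\rho$.
\item Every bilinear circuit for $T_n$ with depth at most $\kappa$ and scalars of modulus at most $2^\kappa$ has more than $n^\rho$ product gates, however many linear gates it uses.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} gives no bound on rank or border rank with unrestricted coefficients, so it does not contain the theorem of~\cite{Lov}. To our knowledge, however, no superlinear bound was known for tensors constructed in polynomial time with an $\NP$ oracle, even against exact decompositions with coefficients in $\{0,\pm1\}$.

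Several earlier results are related. The bounded-coefficient lower bounds of Morgenstern~\cite{Mor} and Raz~\cite{Raz} count linear gates as well as products, and exceed the input length by a logarithmic factor. Tensors of high border rank are known over number fields of exponential degree; see~\cite{Nar}. Our task reduces to range avoidance~\cite{Kor}, but the known general results for that problem use symmetric alternation~\cite{CHR,Li} or Merlin--Arthur queries~\cite{RW}. Chukhin--Kulikov--Mihajlin--Smirnova~\cite{CKMS} obtain small families containing tensors of superlinear rank under hardness assumptions. Closest in technique is the work of Chukhin--Gajulapalli--Golovnev--Mihajlin~\cite{CGGM}. They test set-multilinear identities over $\mathbb Z$ by computing a sum of squared coefficients, also under a bound on coefficient size. They deduce that either a Boolean or an arithmetic circuit lower bound holds. We use the same positivity principle, and our conclusion has no Boolean alternative.

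\subsection{Proof overview}

The proof follows the algorithmic method of Williams~\cite{Wil13}. Suppose that every sign tensor met by our algorithm is close to a short sum of rank-one tensors. We show that a nondeterministic computation of length $n^{3-o(1)}$ can then be verified in time $n^{3-\Omega(1)}$. Diagonalization produces a computation for which this fails, and the oracle finds a tensor responsible for the failure. For this last step we adapt the hierarchy theorem of Fortnow--Santhanam~\cite{FS} and its refuter due to Chen--Lyu--Williams~\cite{CLW}.

The history of the computation is stored in a few $0/1$ tensors, which the verifier receives as sums of about $r=n^\rho$ rank-one terms. The history is correct if these tensors satisfy certain linear equations and certain equations $X\odot Y=Z$, where $\odot$ is the entrywise product. The linear equations are easy to check, because the Euclidean norm of a short sum can be computed from three Gram matrices.

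The difficulty lies in the products. Following~\cite{Wil18}, one would expand $\|X\odot Y-Z\|^2$, but this has $r^4\ge n^4$ terms. Instead we use, twice, the fact that a product of $q\times q$ matrices contains $q^{2-o(1)}$ independent scalar products.
\begin{enumerate}
\item The first use turns $X\odot Y$ into part of a product of two $n^{3/2}\times n^{3/2}$ matrices. The second of these matrices has $n^3$ entries, so it can be viewed as a tensor and replaced by a short sum.
\item The second use shows that any $n^{1-o(1)}$ terms of this sum add up to a product of three operators, each of which applies an $n\times n$ matrix to part of the index.
\end{enumerate}
Hence the map $X\mapsto X\odot Y$ is approximately a sum of about $r/n$ compositions of simple maps. Each simple map either acts on one tensor factor or exchanges two binary digits of the index, so it increases the number of rank-one terms by a factor of at most four. The certificate gives a fresh short sum after each simple map, and the verifier checks each step by a norm computation. With $b=n^\beta$, the total time is about $(rb)^3n^{\omega-3}$, which is less than $n^3$ in the stated range.

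\subsection{Open questions}

\begin{enumerate}
\item Can the coefficient bound be removed? Is there an analogue over finite fields, where no such bound is needed? Our zero test, Lemma~\ref{lem:norm}(i), relies on positivity.
\item Can the oracle be removed?
\item Can $\rho$ be taken close to $2$? Any verifier that forms the Gram matrices requires $\rho<3/2$.
\end{enumerate}

\subsection{Organization}

Section~\ref{sec:background} recalls standard tools. Section~\ref{sec:short} explains how to find short decompositions and compute with them. Section~\ref{sec:products} treats entrywise products. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:construction}.

\section{Background}\label{sec:background}

We write $[m]=\{0,\dots,m-1\}$ and take logarithms to base $2$. The Euclidean norm of a tensor is $\|\cdot\|$. The notation $\tO$ hides powers of $\log n$, and $n$ is always assumed to be sufficiently large. For a positive integer $p$, let
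\[
 \DD_p=2^{-p}\mathbb Z\cap[-2^p,2^p].
\]

Running times refer to a random access machine with a finite program, finitely many registers, and words of $\lceil100\log n\rceil$ bits. It has the usual arithmetic, bitwise, branching, load and store instructions. A nondeterministic program may also guess one bit at each step. Initially the memory is zero and one register holds $n$. An input $y\in\{0,1\}^\nu$ is loaded during the first $\nu$ steps, with step $x$ writing $y_x$ to cell $x$.

For every fixed $\theta>\omega$, two $n\times n$ matrices over $\DD_p$, with $p\le n^{O(1)}$, can be multiplied exactly in time $\tO(n^\theta p)$. Indeed, $\omega$ is the same over $\mathbb Q$ and $\CC$~\cite[Chapter~15]{BCS}. We may therefore apply a fixed rational bilinear algorithm recursively, after clearing denominators. All intermediate integers have $O(p+\log n)$ bits, and integer arithmetic takes quasilinear time.

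The next lemma is the Ruzsa--Szemer\'edi construction~\cite{RS}. See~\cite{Str87} for the related degeneration of matrix multiplication to a diagonal tensor.

\begin{lemma}\label{lem:triples}
Given a large power of two $q$, one can compute in time $q^{2+o(1)}$ a power of two $s=q^{2-o(1)}$ with $s\le q^2$, and triples $(u_i,v_i,w_i)\in[q]^3$ for $i\in[s]$, with the following properties. Any two of $u_i,v_i,w_i$ determine $i$, and
\begin{equation}\label{eq:triples}
 u_i=u_k,\quad v_i=v_j,\quad w_j=w_k
 \qquad\Longleftrightarrow\qquad i=j=k.
\end{equation}
\end{lemma}

\begin{proof}
Behrend's construction~\cite{Beh} gives, in time $q^{1+o(1)}$, a set $S\subseteq[q/4]$ of size $q^{1-o(1)}$ with no nontrivial three-term arithmetic progression. Consider the triples $(x,x+d,x+2d)$ with $x\in[q/2]$ and $d\in S$. Keep $s$ of them, where $s$ is the largest possible power of two. Any two coordinates determine $(x,d)$. The three equalities in \eqref{eq:triples} give $d_i+d_j=2d_k$. Hence $d_i=d_j=d_k$, and then $x_i=x_j=x_k$.
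\end{proof}

We also need to express a computation by a few equations between tensors. The method of sorting the memory accesses and routing them through a network is standard~\cite{GS,PS}. We give a proof to fix the form of the equations.

Let $s\le n$ be a power of two and put $L=s^3$. Identify $[L]$ with $[s]^3$ by $x=is^2+js+k$. Let $\mathbf 1$ be the all-ones tensor on $[s]^3$, and let $D_m(x)$ be the $m$th binary digit of $x$. A \emph{move} is either the map $x\mapsto x+1\bmod L$ or a map that flips one fixed binary digit of $x$.

\begin{lemma}\label{lem:system}
Given a nondeterministic program $P$ and numbers $n$, $s$ and $\nu<L$, one can compute a system $\Phi$ of equations in unknown tensors from $\{0,1\}^{[s]^3}$, with a distinguished unknown $U$, such that:
\begin{enumerate}
\item For fixed $P$, the size of $\Phi$ and the time to compute it are $\tO(1)$.
\item Each equation has one of the forms
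\[
 Z=X\odot Y,\qquad Z=\mathbf 1-X,\qquad Z=X\circ\pi,\qquad Z=D_m,
\]
where $X,Y,Z$ are unknowns and $\pi$ is a move.
\item $P$ accepts $y\in\{0,1\}^\nu$ in fewer than $L$ steps if and only if $\Phi$ has a solution with $U(x)=y_x$ for all $x<\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Describe a run by records $\mathcal A(x)$, $x\in[L]$, of $O(\log n)$ bits each. The record $\mathcal A(x)$ contains the time $x$, the program counter and registers before step $x$, and the bit $U(x)$ loaded or guessed at that step. It also contains one memory access, consisting of an address, an old value and a new value. A step that does not use memory reads cell $0$, and a halted machine idles. Each bit position in the record gives one unknown tensor.

We require that the times are correct, that $\mathcal A(0)$ holds the initial state, and that $\mathcal A(L-1)$ holds an accepting state. We also require that each memory access and each change of state follows the program, taking the recorded old value on trust. These are conditions on $(x,\mathcal A(x),\mathcal A(x+1))$.

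Let $\mathcal B$ be the list of records sorted by address and then by time. The old values are all correct if and only if the first record for each address has old value zero, and every other record has old value equal to the new value of its predecessor in $\mathcal B$. This requirement and sortedness are conditions on $(x,\mathcal B(x),\mathcal B(x+1))$.

It remains to require that $\mathcal B$ is a rearrangement of $\mathcal A$. By the Bene\v s network~\cite{Ben}, every permutation of $[L]$ is a product of $2\log L-1$ layers. The $j$th layer exchanges some of the pairs $\{x,\pi_j(x)\}$, where $\pi_j$ flips a digit that depends only on $j$. Introduce lists $\mathcal A_0=\mathcal A,\mathcal A_1,\dots,\mathcal A_{2\log L-1}=\mathcal B$. Require that $\mathcal A_{j-1}$ and $\mathcal A_j$ have the same two records, in either order, at the positions $x$ and $\pi_j(x)$.

All these conditions are tested by one Boolean circuit of size $\tO(1)$ with AND and NOT gates, which is the same for every $x$. Its inputs are digits of $x$ and values of unknowns at $x$ or at moves of $x$. Introduce an unknown and a defining equation for each moved value, each digit and each gate. Finally, use auxiliary unknowns to set the output equal to $\mathbf 1-U\odot(\mathbf 1-U)$, which is $\mathbf 1$.
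\end{proof}

\section{Short decompositions}\label{sec:short}

We now fix the parameters used until the end of the proof of Theorem~\ref{thm:main}. Assume that $\rho$ and $\beta$ are rational and that $n=q^2$ with $q$ a power of two. These assumptions are removed in Section~\ref{sec:construction}. Put
\[
 r=\lceil n^\rho\rceil,\qquad b=\lceil n^\beta\rceil,\qquad \lambda=\rho+\beta.
\]
Since $\lambda<2-\omega/3$, we can choose rationals $\theta>\omega$ and $\varepsilon>0$ such that
\begin{equation}\label{eq:tau}
 \tau:=3\lambda+\theta-3<3-2\varepsilon.
\end{equation}
Note that $1<\lambda<4/3$ and $2\lambda<\tau$. Fix $s=n^{1-o(1)}$ and the triples from Lemma~\ref{lem:triples}, and put $V=(\RR^n)^{\otimes3}$.

A sign tensor $T$ is \emph{hard} if $\TR_b(T)>r$. An \emph{$(R,p)$-decomposition} is a list of at most $R$ triples $(f_\ell,g_\ell,h_\ell)$ of vectors in $\DD_p^n$. We use the same symbol for the list and for the tensor $\sum_\ell f_\ell\otimes g_\ell\otimes h_\ell$.

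\begin{lemma}\label{lem:norm}
Let $\psi$ be an $(R,p)$-decomposition, where $n\le R\le n^2$ and $p\le n$.
\begin{enumerate}
\item The number $\|\psi\|^2$ can be computed exactly in time $\tO(R^2n^{\theta-2}p)$.
\item Given $M\in\DD_p^{n\times n}$, an $(R,2p+\log n)$-decomposition of $(M\otimes I\otimes I)\psi$ can be computed in time $\tO(Rn^{\theta-1}p)$.
\item Given $i\in[n]$, the slice $\psi(i,\cdot,\cdot)$ can be computed in time $\tO(Rn^{\theta-1}p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the familiar identity
\[
 \|\psi\|^2=\sum_{\ell,\ell'}\langle f_\ell,f_{\ell'}\rangle\langle g_\ell,g_{\ell'}\rangle\langle h_\ell,h_{\ell'}\rangle.
\]
Each Gram matrix requires $\lceil R/n\rceil^2$ products of $n\times n$ matrices, and the final sum takes time $\tO(R^2p)$. For (ii), multiply $M$ by the $n\times R$ matrix with columns $f_\ell$. For (iii), the slice $\sum_\ell f_\ell(i)g_\ell h_\ell^{\mathsf T}$ is the product of an $n\times R$ matrix and an $R\times n$ matrix.
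\end{proof}

We say that \emph{the constructor can supply} an object if there is a deterministic algorithm with an $\NP$ oracle, running in time $n^{O(1)}$, that outputs either such an object or a hard tensor. The constructor has enough time to write out tensors in full.

\begin{lemma}\label{lem:compress}
Let $a$ be an integer with $\log n\le a\le n$. Let $\psi\in V$ have rational entries of bit length $n^{O(1)}$, with $\|\psi\|_\infty\le2^a$. The constructor can supply a $(108ar,\,3b+21a)$-decomposition $\psi'$ with $\|\psi-\psi'\|\le2^{-a}$.
\end{lemma}

\begin{proof}
First let $T$ be a sign tensor that is not hard, and take a sum witnessing $\TR_b(T)\le r$. Its real part is a sum of at most $4r$ real rank-one terms with coefficients bounded by $2^b$. Round each coefficient toward zero to a multiple of $2^{-3b}$. This changes each entry by at most $12r2^{-b}\le0.1$. Thus $T$ is within entrywise distance $0.6$ of a $(4r,3b)$-decomposition.

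The existence of such a decomposition is an $\NP$ question. So, given any sign tensor, we can either find one by prefix search or conclude that the tensor is hard. In the second case we output the tensor and stop.

We now reduce the error repeatedly. Put $\mu_j=2^a(3/4)^j$ and $\varphi_0=\psi$, and suppose that $\|\varphi_j\|_\infty\le\mu_j$. Every number in $[-1,1]$ is within $1/8$ of a number of the form $\pm\frac12\pm\frac14\pm\frac18$. Hence we can compute sign tensors $S_1,S_2,S_3$ with
\[
 \Bigl\|\varphi_j-\mu_j\sum_{i=1}^3 2^{-i}S_i\Bigr\|_\infty\le\frac{\mu_j}8.
\]
Find a $(4r,3b)$-decomposition $S_i'$ within entrywise distance $0.6$ of each $S_i$, and put $\varphi_{j+1}=\varphi_j-\mu_j\sum_i2^{-i}S_i'$. Then
\[
 \|\varphi_{j+1}\|_\infty\le\mu_j\bigl(\tfrac18+\tfrac78\cdot0.6\bigr)\le\mu_{j+1}.
\]
After $9a$ rounds, set $\psi'=\psi-\varphi_{9a}$. Since $(3/4)^9<2^{-7/2}$ and $n\le2^a$,
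\[
 \|\psi-\psi'\|\le n^{3/2}\,2^a(3/4)^{9a}\le2^{-a}.
\]
The sum $\psi'$ has at most $9a\cdot3\cdot4r$ terms. Each scalar $\mu_j2^{-i}$ is a multiple of $2^{-18a-3}$ and is at most $2^a$. Absorbing it into the first vector of each term leaves all coefficients in $\DD_{3b+21a}$.
\end{proof}

We use this lemma at two levels of accuracy. Put
\[
 a_0=4\log n,\qquad p_0=3b+21a_0,\qquad K=(n2^{p_0})^3,\qquad a_1=\log(Kn^4).
\]
A $(108ar,\,3b+21a)$-decomposition is \emph{coarse} if $a=a_0$ and \emph{fine} if $a=a_1$. A coarse decomposition has $\tO(r)$ terms, and a fine one has $O(rb)$ terms. In both cases the coefficients have $O(b)$ bits. Lemma~\ref{lem:compress} gives error at most $n^{-4}$ in the coarse case, and at most $\eta:=1/(Kn^4)$ in the fine case.

\section{Verifying entrywise products}\label{sec:products}

In this section we show how to verify $X\odot Y\approx Z$ in time $n^{\tau+o(1)}$. We first describe a class of linear maps whose action can be verified quickly. We then approximate $X\mapsto X\odot Y$ by a map in this class.

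\begin{definition}
An index in $[n]^3$ has $3\log n$ binary digits. A linear map $V\to V$ is \emph{elementary} if it permutes the entries by exchanging two of these digits, or if it equals $M\otimes I\otimes I$ with $M\in\DD_{p_0}^{n\times n}$. A \emph{chain} is a composition of $O(\log n)$ elementary maps, all but at most three of which have operator norm at most $1$. The implied constant is absolute.
\end{definition}

An elementary map has operator norm at most $n2^{p_0}$. Hence any composition of consecutive maps in a chain has operator norm at most $K$.

\begin{lemma}\label{lem:chains}
Let $\Gamma$ be a given sum of $t\le\sqrt n$ chains, and let $X,Z$ be coarse decompositions with $\|X\|\le n^2$. There is an algorithm that reads a certificate of $\tO(tnrb^2)$ bits, runs in time $\tO(tr^2b^3n^{\theta-2})$, and either rejects or outputs $\Delta^2$ for a number $\Delta\ge0$ with
\[
 \bigl|\,\Delta-\|\Gamma X-Z\|\,\bigr|\le n^{-3}.
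\]
The constructor can supply a certificate that is not rejected.
\end{lemma}

\begin{proof}
After inserting identity maps, we may write $\Gamma=\sum_{j=1}^tQ_{j,m}\cdots Q_{j,1}$, where the $Q_{j,i}$ are elementary and $m=O(\log n)$. The certificate consists of fine decompositions $\psi_{j,i}$ and $\sigma_j$ for $1\le j\le t$ and $1\le i\le m$, and so has the stated length. Put $\psi_{j,0}=X$ and $\sigma_0=0$. The algorithm rejects unless
\begin{equation}\label{eq:steps}
 \|\psi_{j,i}-Q_{j,i}\psi_{j,i-1}\|\le\eta,\qquad
 \|\sigma_j-\sigma_{j-1}-\psi_{j,m}\|\le\eta
\end{equation}
for all $i$ and $j$. If these hold, it outputs $\Delta^2=\|\sigma_t-Z\|^2$.

We first bound the time. An exchange of two digits in the same tensor factor permutes the coordinates of that factor. An exchange between different factors acts on the two digits as $\sum_{\alpha,\alpha'\in\{0,1\}}e_{\alpha\alpha'}\otimes e_{\alpha'\alpha}$, where the $e_{\alpha\alpha'}$ are the $2\times2$ matrix units. It therefore replaces each rank-one term by four. The other elementary maps are handled by Lemma~\ref{lem:norm}(ii). Thus each tensor whose norm is needed has a computable decomposition with $O(rb)$ terms and $O(b)$-bit coefficients. By Lemma~\ref{lem:norm}(i), each of the $O(tm)$ norms takes time $\tO(r^2b^3n^{\theta-2})$.

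Next, suppose that \eqref{eq:steps} holds. We have
\begin{equation}\label{eq:telescope}
 \psi_{j,i}-Q_{j,i}\cdots Q_{j,1}X
 =\sum_{k=1}^{i}Q_{j,i}\cdots Q_{j,k+1}\bigl(\psi_{j,k}-Q_{j,k}\psi_{j,k-1}\bigr),
\end{equation}
and each summand has norm at most $K\eta$. Therefore
\[
 \|\sigma_t-\Gamma X\|\le t(mK+1)\eta\le t(m+1)n^{-4}\le n^{-3},
\]
which gives the claimed accuracy.

The constructor builds the certificate in order, by applying Lemma~\ref{lem:compress} with $a=a_1$ to each $Q_{j,i}\psi_{j,i-1}$ and each $\sigma_{j-1}+\psi_{j,m}$. We check the size hypothesis of that lemma. Applying $Q_{j,i}$ to \eqref{eq:telescope} for the index $i-1$ gives
\[
 \|Q_{j,i}\psi_{j,i-1}\|\le K\|X\|+mK\eta\le Kn^2+1.
\]
It follows that $\|\sigma_{j-1}+\psi_{j,m}\|\le t(Kn^2+2)$. Both bounds are at most $Kn^4=2^{a_1}$.
\end{proof}

\subsection{From products to chains}

Since $n=q^2$, a tensor $\psi\in V$ is a function $\psi(z_1,\dots,z_6)$ of six base-$q$ digits. Its three factors are indexed by $(z_1,z_2)$, $(z_3,z_4)$ and $(z_5,z_6)$. We also regard $\psi$ as a $q^3\times q^3$ matrix, with rows indexed by $(z_1,z_2,z_3)$ and columns by $(z_4,z_5,z_6)$. Write $\psi*\varphi$ for the product of such matrices, and recall that $\|\psi*\varphi\|\le\|\psi\|\,\|\varphi\|$.

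Any permutation of the six digits is a product of fewer than $3\log n$ exchanges of binary digits. Consequently, a matrix $M\in\DD_{p_0}^{n\times n}$ can be applied to any ordered pair of the six digits using $O(\log n)$ exchanges and one map $M\otimes I\otimes I$.

Let $V_s\subseteq V$ be the space of tensors supported on $[s]^3$. Define $E_{uv}:V\to V$ by sending $e_i\otimes e_j\otimes e_k$, for $i,j,k\in[s]$, to the standard basis tensor with digits
\[
 (u_i,u_j,u_k,\;v_i,v_j,v_k),
\]
and sending all other standard basis tensors to zero. Define $E_{vw}$ and $E_{uw}$ in the same way. The map $E_{uv}$ is $J\otimes J\otimes J$ followed by a permutation of digits, where $Je_i=e_{(u_i,v_i)}$ for $i\in[s]$ and $Je_i=0$ otherwise. By Lemma~\ref{lem:triples}, $J$ is a partial permutation matrix. Hence the three maps $E_{uv},E_{vw},E_{uw}$ and their transposes are chains in which every step has operator norm at most $1$.

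\begin{lemma}\label{lem:embed}
For all $X,Y\in V_s$,
\[
 X\odot Y=E_{uw}^{\mathsf T}\bigl((E_{uv}X)*(E_{vw}Y)\bigr).
\]
\end{lemma}

\begin{proof}
Both sides lie in $V_s$. For $\mathbf i=(i_1,i_2,i_3)\in[s]^3$, put $u_{\mathbf i}=(u_{i_1},u_{i_2},u_{i_3})$, and define $v_{\mathbf i}$ and $w_{\mathbf i}$ likewise. The entry of the right side at $\mathbf k\in[s]^3$ is the entry of the matrix product in row $u_{\mathbf k}$ and column $w_{\mathbf k}$. This is the sum of $X(\mathbf i)Y(\mathbf j)$ over all $\mathbf i,\mathbf j$ with $u_{\mathbf i}=u_{\mathbf k}$, $v_{\mathbf i}=v_{\mathbf j}$ and $w_{\mathbf j}=w_{\mathbf k}$. By \eqref{eq:triples}, the only such pair is $\mathbf i=\mathbf j=\mathbf k$.
\end{proof}

The next lemma is the key step. It handles $s=n^{1-o(1)}$ rank-one terms with a single chain.

\begin{lemma}\label{lem:factor}
If $W$ is an $(s,p_0)$-decomposition, then $\psi\mapsto\psi*W$ is a chain. It can be written down in time $\tO(n^2b)$.
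\end{lemma}

\begin{proof}
Adding zero terms if necessary, write
\[
 W(z_1,\dots,z_6)=\sum_{\ell\in[s]}f_\ell(z_1,z_2)\,g_\ell(z_3,z_4)\,h_\ell(z_5,z_6).
\]
Define $n\times n$ matrices $F,G,H$ by setting, for each $\ell\in[s]$,
\begin{align*}
 F_{(u_\ell,v_\ell),(z_1,z_2)}&=f_\ell(z_1,z_2),\\
 G_{(w_\ell,z_4),(v_\ell,z_3)}&=g_\ell(z_3,z_4),\\
 H_{(z_5,z_6),(u_\ell,w_\ell)}&=h_\ell(z_5,z_6),
\end{align*}
and setting all other entries to zero. Any two of $u_\ell,v_\ell,w_\ell$ determine $\ell$, so these matrices are well defined and have entries in $\DD_{p_0}$. Consider the sum
\begin{equation}\label{eq:factor}
 \sum_{u,v,w\in[q]}H_{(z_5,z_6),(u,w)}\;G_{(w,z_4),(v,z_3)}\;F_{(u,v),(z_1,z_2)}.
\end{equation}
It equals the sum of $f_i(z_1,z_2)g_j(z_3,z_4)h_k(z_5,z_6)$ over all $i,j,k$ with $u_i=u_k$, $v_i=v_j$ and $w_j=w_k$. By \eqref{eq:triples}, this is $W(z_1,\dots,z_6)$.

Now leave the three row digits of $\psi$ untouched, and act on its three column digits by
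\[
 (z_1,z_2,z_3)\xrightarrow{\ F\ }(u,v,z_3)\xrightarrow{\ G\ }(u,w,z_4)
 \xrightarrow{\ H\ }(z_5,z_6,z_4)\longrightarrow(z_4,z_5,z_6).
\]
Here $F$ and $H$ act on the first two column digits, $G$ acts on the last two, and the final arrow is a permutation. The coefficient with which $(z_1,z_2,z_3)$ contributes to $(z_4,z_5,z_6)$ is \eqref{eq:factor}, so the result is $\psi*W$. Only the three steps given by $F,G,H$ can have operator norm greater than $1$.
\end{proof}

We say that a decomposition is \emph{supported on $[s]$} if all of its vectors are. Such a decomposition represents a tensor in $V_s$.

\begin{proposition}\label{prop:product}
Let $X,Y,Z$ be coarse decompositions supported on $[s]$, with $\|X\|,\|Y\|\le n^2$. There is a test that reads a certificate of $n^{2\lambda+o(1)}$ bits, runs in time $n^{\tau+o(1)}$, and has the following properties.
\begin{enumerate}
\item If it accepts, then $\|X\odot Y-Z\|\le7/n$.
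\item If $\|X\odot Y-Z\|\le1/n$, then the constructor can supply an accepted certificate.
\end{enumerate}
\end{proposition}

\begin{proof}
The certificate begins with a coarse decomposition $W$, which is meant to approximate $E_{vw}Y$. Split its terms into groups of size at most $s$. This gives $W=W_1+\dots+W_t$ with
\[
 t=\lceil108a_0r/s\rceil=n^{\rho-1+o(1)}\le\sqrt n.
\]
By Lemma~\ref{lem:factor}, the map
\[
 \Gamma\psi=\sum_{j=1}^tE_{uw}^{\mathsf T}\bigl((E_{uv}\psi)*W_j\bigr)
\]
is a sum of $t$ chains. By Lemma~\ref{lem:embed},
\begin{equation}\label{eq:gamma}
 \|\Gamma X-X\odot Y\|\le\|X\|\,\|W-E_{vw}Y\|\le n^2\|W-E_{vw}Y\|.
\end{equation}

The rest of the certificate consists of two certificates for Lemma~\ref{lem:chains}. They yield an estimate $\Delta_1$ of $\|E_{vw}Y-W\|$ and an estimate $\Delta_2$ of $\|\Gamma X-Z\|$. The test accepts if neither is rejected, $\Delta_1\le2n^{-3}$, and $\Delta_2\le3/n$. The length and running time are
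\[
 \tO(tnrb^2)=n^{2\lambda+o(1)},\qquad
 \tO(tr^2b^3n^{\theta-2})=n^{3\lambda+\theta-3+o(1)}=n^{\tau+o(1)}.
\]

If the test accepts, then $\|W-E_{vw}Y\|\le3n^{-3}$ and $\|\Gamma X-Z\|\le4/n$. Together with \eqref{eq:gamma}, this proves (i).

For (ii), the constructor applies Lemma~\ref{lem:compress} to $E_{vw}Y$ with $a=a_0$. This gives $W$ with $\|W-E_{vw}Y\|\le n^{-4}$. It then supplies the two certificates of Lemma~\ref{lem:chains}. We get $\Delta_1\le n^{-4}+n^{-3}$, and \eqref{eq:gamma} gives $\Delta_2\le n^{-1}+n^{-2}+n^{-3}$. So the test accepts.
\end{proof}

\section{The construction}\label{sec:construction}

Put $L=s^3=n^{3-o(1)}$ and $\nu=\lceil n^{2\lambda+\varepsilon}\rceil$. By \eqref{eq:tau} and $2\lambda<\tau$, we have $\nu<L$. We first combine the preceding results into a fast verifier for arbitrary computations.

\begin{proposition}\label{prop:verifier}
There is a deterministic algorithm $\Ver(P,y,z)$, which is given $n$, a nondeterministic program $P$ and strings $y,z\in\{0,1\}^\nu$, with the following properties for each fixed $P$ and all large $n$.
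\begin{enumerate}
\item It runs in time $n^{\tau+\varepsilon+o(1)}$.
\item If $\Ver(P,y,z)$ accepts, then $P$ accepts $y$.
\item If $P$ accepts $y$ in fewer than $L$ steps, then, given $y$, the constructor can supply a string $z$ such that $\Ver(P,y,z)$ accepts.
\end{enumerate}
\end{proposition}

\begin{proof}
Compute the system $\Phi$ of Lemma~\ref{lem:system}, and add the equation $X=X\odot X$ for every unknown $X$. The string $z$ encodes a coarse decomposition $\widehat X$ supported on $[s]$ for each unknown $X$. It also encodes a certificate for Proposition~\ref{prop:product} for each product equation. There are $\tO(1)$ unknowns and equations, so these data occupy $n^{2\lambda+o(1)}\le\nu$ bits. Unused bits are ignored, and malformed strings are rejected. The verifier accepts if all of the following checks succeed.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\widehat X\|\le n^2$ for every unknown $X$.
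\item For every equation $Z=X\odot Y$, the test of Proposition~\ref{prop:product} accepts $\widehat X,\widehat Y,\widehat Z$.
\item For every other equation, the two sides are within Euclidean distance $1/n$ after the decompositions are substituted for the unknowns.
\item $|\widehat U(x)-y_x|\le1/n$ for all $x<\nu$.
\end{enumerate}

\emph{Running time.} Checks (a) and (b) take time $n^{\tau+o(1)}$. For (c), note that $\mathbf 1$ and $D_m$ have rank one, and that flipping a digit permutes the coordinates of one factor. The successor map is
\[
 (i,j,k)\longmapsto
 \begin{cases}
  (i,\,j,\,k+1),&k<s-1,\\
  (i,\,j+1,\,0),&k=s-1,\ j<s-1,\\
  (i+1\bmod s,\,0,\,0),&k=j=s-1.
 \end{cases}
\]
Each case acts on the three indices separately, so composition with this map replaces each rank-one term by three. Thus Lemma~\ref{lem:norm}(i) performs (c) in time $n^{\tau+o(1)}$. The positions $x<\nu$ lie in the first $\lceil\nu/s^2\rceil$ slices of $\widehat U$. By Lemma~\ref{lem:norm}(iii), check (d) takes time
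\[
 \lceil\nu/s^2\rceil\cdot\tO(rbn^{\theta-1})
 =n^{(2\lambda+\varepsilon-2)+(\lambda+\theta-1)+o(1)}=n^{\tau+\varepsilon+o(1)}.
\]

\emph{Soundness.} Suppose that the verifier accepts. By the added equations, each entry $\xi$ of each $\widehat X$ satisfies $|\xi(\xi-1)|\le7/n$. Hence $\xi$ is within $14/n$ of $0$ or $1$. Round every entry on $[s]^3$ to that value. The rounded tensors satisfy every equation of $\Phi$, and the conditions $U(x)=y_x$, up to an entrywise error of $O(1/n)$. Both sides are integers, so these equations hold exactly. By Lemma~\ref{lem:system}, $P$ accepts $y$.

\emph{Construction of $z$.} Suppose that $P$ accepts $y$ in fewer than $L$ steps. The constructor uses the oracle to find a $0/1$ solution of $\Phi$ that extends $y$. It pads each tensor $X$ of this solution with zeros and applies Lemma~\ref{lem:compress} with $a=a_0$. It then sets all vector coordinates outside $[s]$ to zero, which cannot increase the error. This gives $\|\widehat X-X\|\le n^{-4}$ for every $X$, so (a), (c) and (d) hold. Every product equation holds up to Euclidean error $4n^{-4}$, so Proposition~\ref{prop:product}(ii) provides the certificates for (b).
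\end{proof}

We now apply the verifier to a program that is designed to defeat it, as in~\cite{FS,CLW}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $\{0,1\}^\nu$ with the integers $0,\dots,2^\nu-1$. By the recursion theorem, a program may use its own text. Let $P$ be the following nondeterministic program, with input $y$.
\begin{enumerate}[label=\textup{\arabic*.}]
\item If $\Ver(P,0,y)$ accepts, then reject.
\item Otherwise, if $y=2^\nu-1$, then accept.
\item Otherwise, guess $z\in\{0,1\}^\nu$, and accept if and only if $\Ver(P,y+1,z)$ accepts.
\end{enumerate}
The verifier uses the text of $P$ only to write down $\Phi$, and never runs $P$. By Proposition~\ref{prop:verifier}(i) and \eqref{eq:tau}, every run of $P$ therefore halts within $n^{3-\varepsilon}<L$ steps.

Call $y$ \emph{certified} if $\Ver(P,y,z)$ accepts for some $z$. We claim that $0$ is not certified. Suppose instead that $\Ver(P,0,z_0)$ accepts. By Proposition~\ref{prop:verifier}(ii), $P$ accepts every certified input. By the definition of $P$, if it accepts $y<2^\nu-1$, then $y+1$ is certified. Induction from $y=0$ shows that $P$ accepts every input. But $P$ rejects $z_0$ in its first step. This contradiction proves the claim.

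Thus the first step never rejects. If we declare $2^\nu$ to be certified, then for every $0\le y<2^\nu$,
\[
 P\text{ accepts }y\quad\Longleftrightarrow\quad y+1\text{ is certified}.
\]
Being certified is an $\NP$ property. Since $0$ is not certified and $2^\nu$ is, binary search with $\nu$ oracle queries finds $y_*$ such that $y_*$ is not certified and $y_*+1$ is certified.

The program $P$ accepts $y_*$, so we may run the constructor of Proposition~\ref{prop:verifier}(iii) on $y_*$. It cannot return an accepted string $z$, because $y_*$ is not certified. It therefore returns a hard tensor. The whole procedure takes polynomial time with an $\NP$ oracle. This proves the theorem for rational $\rho,\beta$ and large powers of four $n$.

In general, choose rationals $\rho'>\rho$ and $\beta'>\beta$ with $\rho'+\beta'<2-\omega/3$. Let $n'$ be the largest power of four with $n'\le n$. Construct a hard tensor for $n',\rho',\beta'$, and extend it to size $n$ with entries $+1$. For large $n$, we have $(n')^{\rho'}\ge n^\rho$ and $(n')^{\beta'}\ge n^\beta$. A sum witnessing $\TR_{n^\beta}(T_n)\le n^\rho$ would thus restrict to a sum contradicting the hardness of the subtensor. For the finitely many remaining $n$, output the all-ones tensor.
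\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), suppose that the number $r$ of terms is at most $n^\rho$. Truncate all the polynomial vectors to degree $d$. The sum then equals $t^dT_n+t^{d+1}N(t)$ for a polynomial tensor $N$. In each entry of $N$, the moduli of the coefficients add up to at most $r(d+1)^32^{3\kappa}\le2^{4\kappa-1}$. Set $t=2^{-4\kappa}$ and divide each $f_\ell(t)$ by $t^d$. The resulting sum is within entrywise distance $1/2$ of $T_n$. Its coefficients have modulus at most $2^{4\kappa^2}(d+1)2^\kappa\le2^{\kappa^3}=2^{n^\beta}$. This contradicts Theorem~\ref{thm:main}.

For (ii), a bilinear circuit with $r$ product gates gives an exact decomposition with $r$ terms. Its coefficients are those of the linear forms computed before and after the products. By induction on depth, they have modulus at most $(2\cdot2^\kappa)^\kappa\le2^{n^\beta}$. Hence $r>n^\rho$.
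\end{proof}

\begingroup
\small
\begin{thebibliography}{99}

\bibitem{Str73} V.~Strassen. Vermeidung von Divisionen. \emph{J. Reine Angew. Math.} 264 (1973), 184--202.

\bibitem{AFT} B.~Alexeev, M.~Forbes and J.~Tsimerman. Tensor rank: some lower and upper bounds. \emph{CCC}, 2011. arXiv:1102.0072.

\bibitem{LM} J.~M. Landsberg and M.~Micha{\l}ek. Towards finding hay in a haystack: explicit tensors of border rank greater than $2.02m$ in $\CC^m\otimes\CC^m\otimes\CC^m$. \emph{Theory of Computing} 21(13) (2025), 1--17.

\bibitem{Lov} B.~Lovitz. Explicit tensors beyond the linear flattening barrier. arXiv:2610.08504, 2026.

\bibitem{EGOW} K.~Efremenko, A.~Garg, R.~Oliveira and A.~Wigderson. Barriers for rank methods in arithmetic complexity. \emph{ITCS}, 2018. arXiv:1710.09502.

\bibitem{Buc} J.~Buczy\'nski. Cactus barriers. arXiv:2602.11309, 2026.

\bibitem{AC} J.~Alman and L.~Chen. Efficient construction of rigid matrices using an NP oracle. \emph{FOCS}, 2019.

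\bibitem{ADV} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu and R.~Zhou. More asymmetry yields faster matrix multiplication. \emph{SODA}, 2025.

\bibitem{OAI} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Mor} J.~Morgenstern. Note on a lower bound of the linear complexity of the fast Fourier transform. \emph{J. ACM} 20 (1973), 305--306.

\bibitem{Raz} R.~Raz. On the complexity of matrix product. \emph{SIAM J. Comput.} 32 (2003), 1356--1369.

\bibitem{Nar} A.~K. Narayanan. Arithmetic circuit lower bounds from sumset expansion. arXiv:2607.15848, 2026.

\bibitem{Kor} O.~Korten. The hardest explicit construction. \emph{FOCS}, 2021.

\bibitem{CHR} L.~Chen, S.~Hirahara and H.~Ren. Symmetric exponential time requires near-maximum circuit size. \emph{STOC}, 2024.

\bibitem{Li} Z.~Li. Symmetric exponential time requires near-maximum circuit size: simplified, truly uniform. \emph{STOC}, 2024.

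\bibitem{RW} H.~Ren and R.~Williams. Near-maximum circuit lower bounds for exponential time with Merlin--Arthur queries. arXiv:2607.09963, 2026.

\bibitem{CKMS} N.~Chukhin, A.~S. Kulikov, I.~Mihajlin and A.~Smirnova. Conditional complexity hardness: monotone circuit size, matrix rigidity, and tensor rank. \emph{STACS}, 2026. arXiv:2411.02936.

\bibitem{CGGM} N.~Chukhin, K.~Gajulapalli, A.~Golovnev and I.~Mihajlin. A little derandomization goes a long way: unconditional circuit lower bounds using low-degree PIT. arXiv:2611.07972, 2026.

\bibitem{Wil13} R.~Williams. Improving exhaustive search implies superpolynomial lower bounds. \emph{SIAM J. Comput.} 42 (2013), 1218--1244.

\bibitem{FS} L.~Fortnow and R.~Santhanam. New non-uniform lower bounds for uniform classes. \emph{CCC}, 2016.

\bibitem{CLW} L.~Chen, X.~Lyu and R.~Williams. Almost-everywhere circuit lower bounds from non-trivial derandomization. \emph{FOCS}, 2020.

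\bibitem{Wil18} R.~Williams. Limits on representing Boolean functions by linear combinations of simple functions: thresholds, ReLUs, and low-degree polynomials. \emph{CCC}, 2018.

\bibitem{BCS} P.~B\"urgisser, M.~Clausen and M.~A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem{RS} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai} 18 (1978), 939--945.

\bibitem{Str87} V.~Strassen. Relative bilinear complexity and matrix multiplication. \emph{J. Reine Angew. Math.} 375/376 (1987), 406--443.

\bibitem{Beh} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA} 32 (1946), 331--332.

\bibitem{GS} Y.~Gurevich and S.~Shelah. Nearly linear time. \emph{Logic at Botik '89}, LNCS 363, 1989.

\bibitem{PS} A.~Polishchuk and D.~A. Spielman. Nearly-linear size holographic proofs. \emph{STOC}, 1994.

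\bibitem{Ben} V.~E. Bene\v s. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.

\end{thebibliography}
\endgroup

\end{document}
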